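# A Nearly Optimal Round Lower Bound for Maximal Independent Set in Distributed Sketching

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a **nearly optimal** lower bound on the number of rounds of vertex sketches needed to find a maximal independent set (MIS). If every vertex of an $n$-vertex graph broadcasts $\mathrm{polylog}(n)$ bits per round, then $\Omega(\log n/(\log\log n)^2)$ rounds are necessary. The bound holds for arbitrary randomized protocols, linear or not.

The best previous bound was $\Omega(\log\log n)$ [Assadi–Kol–Zhang; FOCS 2022], and $O(\log n/\log\log n)$ rounds suffice. Our result shows that Luby's algorithm is close to optimal in the broadcast congested clique, and it separates vertex sketches exponentially from general linear sketches. We also show that one-round $\alpha$-approximate matching takes $\widetilde\Theta(n/\alpha^2)$ bits per vertex.

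The proof undoes the protocol from its last round to its first. We show that the vertex pairs a transcript can certify form a sparse graph, which is determined locally one round in advance. A resampling argument then shows that almost all of the output was already certified a round earlier.

## 1 Introduction

We study the *distributed sketching* model, also known as the broadcast congested clique. Each vertex of a graph knows its own neighbors. In every round, all vertices simultaneously write a short message on a public board. At the end, a referee reads the board and outputs a solution.

This model captures the vertex-based linear sketches of Ahn, Guha, and McGregor [AGM12], on which much of dynamic graph streaming is built. One round of polylogarithmic messages suffices for connectivity [AGM12] and for $(\Delta+1)$-coloring [ACK19].

The two basic greedy problems, matching and MIS, are much harder to sketch. For *general* linear sketches their complexity is well understood. Assadi and Shah [AS22] find an $\alpha$-approximate matching in one pass with $O(n^2/\alpha^3)$ bits, which meets the lower bound of Dark and Konrad [DK20]. With $\widetilde O(n)$ bits per pass, the right number of passes is $\Theta(\log\log n)$, both for MIS [ACG+15, AKNS24] and for $O(1)$-approximate matching [ABK+25].

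For *vertex* sketches, much less is known. The classical MIS algorithms [Lub86, ABI86] take $O(\log n)$ rounds. Assadi, Kol, and Oshman [AKO20] proved that one round requires messages of $n^{1/2-o(1)}$ bits, for MIS and for maximal matching. Assadi, Kol, and Zhang [AKZ22] proved that $r$ rounds require $\Omega(n^{1/20^{r+1}})$ bits. For polylogarithmic messages this gives $\Omega(\log\log n)$ rounds, which to our knowledge is the best bound to date.

Nearly logarithmic round bounds are known for matching when the players hold disjoint sets of edges [BO17], improving on [ANRW15]. Here, however, every edge is seen by both endpoints. This sharing is what makes the sketches of [AGM12] work, and it is the main obstacle to lower bounds.

We therefore ask: *Is the round complexity of MIS for vertex sketches close to $\log\log n$, as for general sketches, or close to $\log n$?* We show that it is close to $\log n$.

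> **Main Result** (Formalized in Theorem 1). Every randomized MIS protocol with $k$-bit messages needs $\Omega(R/\log R)$ rounds, where $R=\log n/\log(k\log n)$. For $k=\mathrm{polylog}(n)$, this is $\Omega(\log n/(\log\log n)^2)$.

For every $k\ge\log^3 n$, a folklore protocol uses $O(R)$ rounds (Appendix A). So our bound is optimal up to the factor $\log R=O(\log\log n)$, which we do not remove. In terms of bandwidth, $r$ rounds require $k\log n\ge n^{\Omega(1/(r\log 2r))}$. The exponent is nearly inverse-linear in $r$, where previously it was inverse-exponential.

The same round bound holds in the broadcast CONGEST model. It also holds for multi-pass dynamic streaming algorithms built from vertex sketches (Remark 2.2).

**Beyond $\log\log n$.** MIS can be solved in $O(\log\log n)$ rounds if only the *average* message is short [GGK+18]. A stronger bound must therefore use the limit on each individual vertex. We use it in exactly one place.

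Our hard graph consists of cliques, called layers, with dense random bipartite graphs between certain pairs of layers. An MIS must pick one vertex from each layer. Call a non-edge between two layers *known* if it looks far more probable than it did a priori, given the transcript and all the other bipartite graphs. The bandwidth limit implies that the known non-edges can be oriented with small out-degree. Because we condition on all the other bipartite graphs, the two layers can work out this orientation *one round early* from their own inputs.

**Undoing a round.** At the end of the protocol, almost all relevant pairs of output vertices are known. Suppose many of them are known after round $t$. Following the orientation from a few named vertices, most layers can then narrow down their output vertex to a short list after round $t-1$.

Two layers that independently produce unpredictable lists will almost surely have no non-edge between those lists. So most output vertices must be predictable, and non-edges between predictable vertices must already be known after round $t-1$. Arranging the layers along a graph of high girth keeps the number of named vertices small.

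Working backwards in this way is in the spirit of round elimination [MNSW98]. Weighing adaptivity against luck in a random graph is inspired by the query bounds of [FGN+20].

**What about matchings?** Our multi-round argument does not apply to matchings, and their round complexity in this model remains open. For one round, a short separate argument gives the analogue of the bounds in [AS22, DK20]: an $\alpha$-approximation takes $\widetilde\Theta(n/\alpha^2)$ bits per vertex (Theorem 2). In particular, maximal matching takes $\Theta(n)$ bits, closing the gap left in [AKO20].

## 2 Preliminaries

**Notation.** Logarithms are in base two. A set of vertices *spans* the pairs that have both endpoints in it.

### 2.1 Distributed Sketching

**Definition 2.1.** For $r,k\ge1$, an *$(r,k)$-protocol* runs on a graph with vertex set $[n]$ for $r$ rounds. In each round, every vertex writes $k$ bits. These may depend on its name, its neighborhood, public randomness, and all messages of earlier rounds. The *transcript* $\pi_t$ consists of the messages of the first $t$ rounds. The output is a function of $\pi_r$ and the public randomness, and must be correct with probability at least $2/3$ on every graph.

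**Remark 2.2.** An algorithm in which each vertex only decides its own membership in the MIS becomes a protocol after one more round. This covers broadcast CONGEST, where messages reach only neighbors. A streaming algorithm that in each of $r$ passes computes a $k$-bit linear sketch of every vertex's neighborhood, chosen adaptively, is also an $(r,k)$-protocol.

For any fixed input distribution, we may fix the randomness so that the protocol is deterministic and correct with probability at least $2/3$ over the input. We do so throughout.

### 2.2 Standard Tools

**Proposition 2.3** ([ES63]). *For all $m,g\ge3$, there is a simple $m$-regular graph with girth at least $g$ and at most $4m^g$ vertices.*

**Proposition 2.4.** *If every nonempty vertex set $W$ of a graph spans fewer than $K|W|$ edges, then the graph has an orientation with out-degree at most $2K$.*

To see this, repeatedly remove a vertex of minimum degree and direct its remaining edges away from it.

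**Proposition 2.5.** *Among at most $a$ independent events of probability $q$ each, at least $b$ occur with probability at most $(eaq/b)^b$.*

## 3 New Lower Bound Toolkit

Fix a deterministic $(r,k)$-protocol and an integer $K\ge\max\{kr,\,10\log n\}$. We assume that $K$ is large, and in Sections 3–6 the term $o(1)$ refers to $K\to\infty$. Let

$$q:=K^{-50},\qquad \delta:=K^{-49}.$$

### 3.1 Layered Graphs and Resampling

**Definition 3.1** (Layered random graph). There are $M$ disjoint vertex sets $V_1,\dots,V_M$ of size $s$, called *layers*. Each layer is a clique. Some fixed pairs of layers are *links*.

For a link $\beta=ij$, each pair in $V_i\times V_j$ is independently a non-edge with probability $q$, and an edge otherwise. We call these non-edges *compatible* pairs. The set of compatible pairs of $\beta$ is the *block* $E_\beta$.

There are no other edges, and vertices outside the layers are isolated. The *view* of a layer consists of the blocks of all links containing it.

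The neighborhood of a vertex is determined by the view of its layer. Two links are *disjoint* if they share no layer. Let $\mu^t_\beta$ be the law of $E_\beta$ conditioned on $\pi_t$ and all other blocks. The next lemma is the usual rectangle property, adapted to shared edges.

**Lemma 3.2.** *Let $\mathcal B$ be a set of pairwise disjoint links. Conditioned on $\pi_t$ and all blocks outside $\mathcal B$, the blocks $E_\beta$ for $\beta\in\mathcal B$ are independent, with laws $\mu^t_\beta$. Moreover, for $\beta=ij$, the law $\mu^t_\beta$ is determined by each of the following:*

*(a) $\pi_t$ and the blocks other than $E_\beta$ in the views of $i$ and $j$;*

*(b) for $t\ge1$, the transcript $\pi_{t-1}$ and the views of $i$ and $j$.*

*Proof.* Say that a vertex *agrees* with a string $\pi$ if, for every $a\le t$, it writes what $\pi$ records for it in round $a$ when shown the first $a-1$ rounds of $\pi$. By induction on the rounds, $\pi_t=\pi$ exactly when all vertices agree with $\pi$.

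Fix the blocks outside $\mathcal B$. For $\beta=ij\in\mathcal B$, agreement of the vertices in $V_i\cup V_j$ is an event about $E_\beta$ alone. Agreement of a vertex in no link of $\mathcal B$ is already decided. So the conditional law is a product. Its factor for $\beta$ is the prior law of $E_\beta$, conditioned on all of $V_i\cup V_j$ agreeing with $\pi_t$. This factor does not depend on the rest of $\mathcal B$, so it equals $\mu^t_\beta$, and (a) follows.

The conditioning event uses only $\pi_{t-1}$, the blocks in (a), and the round-$t$ messages of $V_i\cup V_j$. Those messages are computed from $\pi_{t-1}$ and the two views. This gives (b). ∎

### 3.2 Known Pairs

**Definition 3.3.** A pair of a link $\beta$ is *likely at time $t$* if it is compatible with probability at least $\delta$ under $\mu^t_\beta$. It is *known at time $t$* if it is likely at time $t$ and is in fact compatible.

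Since $q<\delta$, no pair is known at time $0$. Call the block of a link $ij$ *sparse* if every nonempty $W\subseteq V_i\cup V_j$ with $|W|\le K^{20}$ spans fewer than $K|W|$ compatible pairs.

**Lemma 3.4.** *With probability $1-o(1)$, all blocks are sparse, and the following holds for all $t\le r$ and all links $ij$. Every nonempty $W\subseteq V_i\cup V_j$ spans fewer than $K|W|$ pairs known at time $t$.*

*Proof.* Fix $t$, a link $\beta=ij$, and a set $W$ of size $w$. Put $\lambda:=2K/\delta$. Let $Q$ be the set of likely pairs spanned by $W$, and let $Q'$ consist of its first $\min\{|Q|,\lambda w\}$ elements in a fixed order. Let $\mathcal E$ be the event that $Q'$ contains at least $Kw$ compatible pairs.

Condition on the status of every pair not spanned by $W$. All vertices outside $W$ then have fixed neighborhoods, so $\pi_t$ is determined by the messages of $W$. It therefore takes at most $2^{krw}\le2^{Kw}$ values. By Lemma 3.2(a), each value determines $Q'$. The pairs of $\beta$ spanned by $W$ are still independent, so Proposition 2.5 and a union bound give

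$$\Pr(\mathcal E)\le 2^{Kw}\left(\frac{e\lambda q}{K}\right)^{Kw}=2^{Kw}\left(\frac{2e}{K}\right)^{Kw}\le2^{-Kw}.$$

Next, condition instead on $\pi_t$ and all blocks other than $E_\beta$. This fixes $Q$. If $|Q|\ge\lambda w$, then the number of compatible pairs in $Q'$ has mean at least $\delta\lambda w=2Kw$ and is at most $\lambda w$. So $\mathcal E$ has conditional probability at least $K/\lambda=\delta/2$. It follows that

$$\Pr(|Q|\ge\lambda w)\le(2/\delta)\Pr(\mathcal E).$$

If $|Q|<\lambda w$ and $\mathcal E$ does not occur, then $W$ spans fewer than $Kw$ known pairs. So $W$ violates the bound on known pairs with probability at most $(3/\delta)2^{-Kw}$.

If $w\le K^{20}$, then $W$ spans at least $Kw$ compatible pairs with probability at most $(ewq/K)^{Kw}\le2^{-Kw}$.

There are at most $(r+1)n^{w+2}\le2K\cdot2^{0.3Kw}$ triples $(t,\beta,W)$ with $|W|=w$. The total failure probability is thus at most $8K^{50}\sum_{w\ge1}2^{-0.7Kw}=o(1)$. ∎

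**Definition 3.5** (Pointers). For each link and each time $t$, take the lexicographically first orientation of the known pairs with out-degree at most $2K$. We say that $u$ *points to* $v$ at time $t$ if this orientation directs a pair from $u$ to $v$. If no such orientation exists, the link has no pointers at time $t$.

On the event of Lemma 3.4, every known pair is a pointer in one direction, by Proposition 2.4. The following consequence of Lemma 3.2(b) holds always.

**Claim 3.6.** *For $t\ge1$, the pointers of a link $ij$ at time $t$ are determined by $\pi_{t-1}$ and the views of $i$ and $j$.*

## 4 Main Result and Setup

**Theorem 1.** *There is an absolute constant $c>0$ such that the following holds for all $n\ge4$ and $k\ge1$ with $R:=\log n/\log(k\log n)\ge2$. Every $(r,k)$-protocol that finds an MIS in $n$-vertex graphs has*

$$r\ \ge\ c\cdot\frac{R}{\log R}.$$

Set

$$K:=10k\lceil\log n\rceil,\qquad m:=\left\lfloor\frac{\log n}{101\log K}\right\rfloor,\qquad \rho:=\lceil3\log m\rceil,\qquad s:=K^{100m}.$$

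**Assumption 1** (Range of parameters). We have $r\le\log n$, and $m$ exceeds a sufficiently large absolute constant.

We remove this assumption at the end of the section. Under it, $K\ge\max\{kr,10\log n,m\}$, so Section 3 applies.

**The hard distribution.** By Proposition 2.3, fix an $m$-regular graph $\Lambda$ of girth greater than $2\rho$ with $\nu\le4m^{2\rho+1}$ vertices. We call its vertices *nodes*.

The input is the layered random graph with one layer of size $s$ for each *edge* of $\Lambda$. Two layers are linked when their edges share a node. There are $M=\nu m/2\le K^m$ layers, so $Ms\le n$. Each layer is in $2m-2$ links.

A set of pairwise unlinked layers is a matching of $\Lambda$. Hence

$$\text{any set of pairwise unlinked layers has size at most }\nu/2. \tag{1}$$

We will measure losses in units of

$$\xi:=4(\rho+1)\nu.$$

**Claim 4.1.** *With probability $1-o(1)$, every MIS contains exactly one vertex of each layer.*

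*Proof.* An MIS contains at most one vertex of each layer. Fix a layer $j$ and a choice of at most one vertex from each layer linked to it. The probability that no vertex of $V_j$ is compatible with all the chosen vertices is at most

$$\exp(-sq^{2m-2})=\exp(-K^{100}).$$

There are at most $M(s+1)^{2m}\le2^{K^2}$ such choices. So with probability $1-o(1)$, every independent set that misses a layer can be extended. ∎

Let $x_j$ be the first vertex of $V_j$ in the output, or the first vertex of $V_j$ if the output misses this layer. Each $x_j$ is a function of $\pi_r$. By Claim 4.1, with probability at least $2/3-o(1)$, the pair $(x_i,x_j)$ is compatible for every link $ij$.

**Definition 4.2.** A link $ij$ is *settled at time $t$* if $(x_i,x_j)$ is known at time $t$. A set of layers is settled at time $t$ if every link inside it is.

The proof rests on two lemmas. The first is purely combinatorial, and we prove it in Section 6.

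> **Lemma 4.3** (Few-Roots Lemma). Let $U$ be a set of layers, and give a direction to every link inside $U$. Then there is a set $X\subseteq U$ with $|X|\le\xi$ such that:
>
> 1. $X$ is the vertex set of a forest of links, directed from parent to child, with at most $2|U|/m^2$ roots;
> 2. all but at most $\xi+|U|/16$ layers of $U\setminus X$ have an in-neighbor in $X$.

We use it in Section 5 to prove the second lemma, which is the main step.

> **Lemma 4.4** (Undoing One Round). With probability $1-o(1)$, the following holds for all $t\in[r]$. Every set $J$ of layers that is settled at time $t$ has a subset of size at least $|J|-16\xi$ that is settled at time $t-1$.

*Proof of Theorem 1.* Suppose first that Assumption 1 holds. For a link $ij$, condition on $\pi_r$ and all other blocks. This fixes $(x_i,x_j)$. So the probability that this pair is compatible but not likely at time $r$ is at most $\delta$. There are at most $\nu K^2$ links. By Markov's inequality, with probability $1-o(1)$, at most $\nu$ links have this property.

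Hence, with positive probability, Lemma 4.4 applies and at most $\nu$ links are unsettled at time $r$. Removing one layer from each of these links leaves at least $M-\nu$ layers, and this set is settled at time $r$.

Apply Lemma 4.4 for $t=r,r-1,\dots,1$. We obtain a set of at least $M-\nu-16\xi r$ layers that is settled at time $0$. No pair is known at time $0$, so this set contains no link. By (1),

$$\frac{\nu m}{2}-\nu-64(\rho+1)\nu r\le\frac\nu2,\qquad\text{that is,}\qquad r\ge\frac{m-3}{128(\rho+1)}.$$

As $m=\Theta(R)$, this is $\Omega(R/\log R)$.

**Removing Assumption 1.** If $r>\log n$, then $r>R$ and we are done. If $m$ is bounded by a constant, then so is $R$. In that case the theorem follows from $r\ge1$ by taking $c$ small. ∎

## 5 Main Argument: Undoing One Round

We now prove Lemma 4.4. We first show how a short hint lets each layer compute a list of candidates before round $t$. We then define local tests on these lists, and show that few tests fail for any hint. Finally, we show that many newly settled links would make many tests fail.

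### 5.1 Hints and Lists

**Definition 5.1.** A *hint* consists of:

- a set $X$ of at most $\xi$ layers;
- a rooted forest on $X$ whose edges are links, with at most $\xi/(100m)$ roots;
- a vertex of $V_i$ for each root $i$, and a number in $[2K]$ for each non-root.

**Claim 5.2.** *There are at most $K^{5\xi}$ hints.*

*Proof.* There are at most $(eM/\xi)^\xi\le m^\xi$ choices of $X$. Each layer of $X$ is either a root or has a parent and a number, which gives at most $1+2m\cdot2K\le5mK$ options. So far there are at most $(5m^2K)^\xi\le K^{4\xi}$ choices. The vertices at the roots can be chosen in at most $s^{\xi/(100m)}=K^\xi$ ways. ∎

Fix a time $t\in[r]$ and a hint. We decode the hint into one vertex $y_i\in V_i$ for each $i\in X$. For a root, $y_i$ is given. If $j$ has parent $i$ and number $a$, then $y_j$ is the $a$-th vertex of $V_j$ to which $y_i$ points at time $t$. If there is no such vertex, $y_j$ is the first vertex of $V_j$.

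For a layer $j\notin X$, define its *list*

$$L_j:=\{v\in V_j:\ y_i\text{ points to }v\text{ at time }t\text{ for some }i\in X\text{ linked to }j\}.$$

We always have $|L_j|\le2m\cdot2K\le K^3$. By Claim 3.6,

$$L_j\text{ is determined by }\pi_{t-1}\text{ and the views of the layers in }X\cup\{j\}. \tag{2}$$

### 5.2 The Tests

We keep $t$ and the hint fixed. For a link $\beta=ij$ with $i,j\notin X$ and a vertex $v\in V_j$, let

$$p_\beta(v):=\Pr\big(v\in L_j\ \big|\ \pi_{t-1},\ \text{all blocks other than }E_\beta\big).$$

Define $p_\beta$ on $V_i$ in the same way, using $L_i$. By (2) and Lemma 3.2(a), $p_\beta$ is determined by $\pi_{t-1}$ and the blocks other than $E_\beta$ in the views of $X\cup\{i,j\}$.

Call $v$ *$\beta$-heavy* if $p_\beta(v)\ge K^{-16}$, and *$\beta$-light* otherwise. Since $p_\beta$ sums to at most $K^3$ on each of the two layers, each has at most $K^{19}$ heavy vertices.

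**Definition 5.3** (Tests). There are two kinds of tests, both on layers outside $X$.

- A **link test** is a link $\beta=ij$. It *fails* if some $\beta$-heavy $u\in V_i$ and some $\beta$-heavy $v\in V_j$ form a pair that is compatible but not likely at time $t-1$.
- A **path test** is a sequence of distinct layers $i,j,j',i'$ such that $\beta=ij$, $\gamma=jj'$ and $\beta'=j'i'$ are links. It *fails* if $E_\gamma$ is sparse and some $\beta$-light $v\in L_j$ is compatible with some $\beta'$-light $v'\in L_{j'}$.

Two tests are *disjoint* if they share no layer.

**Lemma 5.4.** *For a fixed time, a fixed hint, and a fixed family of $\xi$ pairwise disjoint tests, the probability that all the tests fail is at most $K^{-11\xi}$.*

*Proof.* Let $\mathcal B$ contain the link $\beta$ of each link test and the two outer links $\beta,\beta'$ of each path test. These links are pairwise disjoint and avoid $X$. Condition on $\pi_{t-1}$ and all blocks outside $\mathcal B$. By Lemma 3.2, the remaining blocks are independent, with laws $\mu^{t-1}_\beta$.

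For $\beta=ij\in\mathcal B$, the only unfixed block in the views of $X\cup\{i,j\}$ is $E_\beta$. This has three consequences:

- The lists $L_i$ and $L_j$ are functions of $E_\beta$ alone.
- The function $p_\beta$ is fixed, and so are the pairs of $\beta$ that are likely at time $t-1$.
- Each $v\in V_j$ belongs to $L_j$ with probability $p_\beta(v)$, and likewise for $V_i$.

The middle block of every path test is also fixed. So the outcome of each test depends only on its own blocks in $\mathcal B$, and the outcomes are independent. It remains to bound each failure probability by $K^{-11}$.

**Link tests.** There are at most $K^{38}$ pairs of heavy vertices. Each one that is not likely is compatible with probability less than $\delta$. So the test fails with probability at most $K^{38}\delta=K^{-11}$.

**Path tests.** We may assume that $E_\gamma$ is sparse. Let $f(v):=p_\beta(v)$ for $\beta$-light $v\in V_j$, and $f(v):=0$ for the other vertices of $V_j$. Define $f'$ on $V_{j'}$ in the same way from $\beta'$. The lists $L_j$ and $L_{j'}$ are independent, so the test fails with probability at most

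$$\sum_{(v,v')\in E_\gamma}f(v)f'(v').$$

The vector $K^{16}f$ has entries in $[0,1]$ and sum at most $K^{19}$. It is therefore a convex combination of indicator vectors of sets of size at most $K^{19}$. The same holds for $K^{16}f'$. By sparsity, there are at most $2K^{20}$ compatible pairs between two such sets. So the sum is at most $2K^{20}/K^{32}\le K^{-11}$. ∎

The hint we eventually use depends on the input, so we need a statement about all hints.

**Lemma 5.5.** *With probability $1-o(1)$, there is no time $t\in[r]$ and no hint for which $\xi$ pairwise disjoint tests all fail.*

*Proof.* A family of $\xi$ disjoint tests is specified by the set of their first layers and by at most $8m^3$ continuations of each. So there are at most $\binom M\xi(8m^3)^\xi\le(8m^4)^\xi\le K^{5\xi}$ families. By Claim 5.2 and Lemma 5.4, the probability in question is at most

$$r\cdot K^{5\xi}\cdot K^{5\xi}\cdot K^{-11\xi}\le K^{1-\xi}=o(1).\qquad∎$$

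### 5.3 Concluding the Proof of Lemma 4.4

Fix an input on which the events of Lemmas 3.4 and 5.5 hold. The rest of the argument is deterministic. Let $J$ be settled at time $t$.

**Claim 5.6.** *The set $J$ does not contain $8\xi$ pairwise disjoint links that are unsettled at time $t-1$.*

*Proof.* Suppose that $\mathcal M$ is a set of $8\xi$ such links, and let $U$ be the set of their $16\xi$ layers.

**Choosing the hint.** For every link $ij$ inside $U$, the pair $(x_i,x_j)$ is known at time $t$. So one of its vertices points to the other at time $t$. Direct the link the same way, and let $X$ be the set given by Lemma 4.3.

Its forest has at most $32\xi/m^2\le\xi/(100m)$ roots. Assign the vertex $x_i$ to each root $i$. To each non-root $j$ with parent $i$, assign the position of $x_j$ among the vertices of $V_j$ to which $x_i$ points. This is a hint, and it decodes to $y_i=x_i$ for all $i\in X$. Consequently, $x_j\in L_j$ for every $j\in U\setminus X$ that has an in-neighbor in $X$.

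**Discarding layers.** Take a maximal family of pairwise disjoint failing tests for this hint and time $t$. Discard:

- the layers of this family, fewer than $4\xi$ by Lemma 5.5;
- the layers of $X$, at most $\xi$;
- the layers of $U\setminus X$ with no in-neighbor in $X$, at most $\xi+|U|/16=2\xi$.

More than $\xi$ links of $\mathcal M$ keep both of their layers. Call these links *surviving*. Every layer $j$ of a surviving link has $x_j\in L_j$. By maximality of the family, no test made up of such layers fails.

**Every surviving link has a light end.** Let $\beta=ij$ survive. The pair $(x_i,x_j)$ is compatible, since it is known at time $t$. It is not known at time $t-1$, so it is not likely at time $t-1$. The link test $\beta$ does not fail, so $x_i$ or $x_j$ is $\beta$-light. Choose a layer of $\beta$ whose output vertex is $\beta$-light, and call it the *light end* of $\beta$.

**Light ends are pairwise unlinked.** Let $\beta=ij$ and $\beta'=j'i'$ be distinct surviving links with light ends $j$ and $j'$. Suppose that $jj'$ is a link. It lies inside $J$, so $(x_j,x_{j'})$ is compatible, and its block is sparse. Also, $x_j\in L_j$ is $\beta$-light and $x_{j'}\in L_{j'}$ is $\beta'$-light. So the path test $i,j,j',i'$ fails, which is impossible.

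We have found more than $\xi>\nu/2$ pairwise unlinked layers. This contradicts (1). ∎

Now take a maximal set of pairwise disjoint links inside $J$ that are unsettled at time $t-1$, and remove their layers from $J$. By Claim 5.6, fewer than $16\xi$ layers are removed. By maximality, the remaining set is settled at time $t-1$. This proves Lemma 4.4. ∎

## 6 Few-Roots Lemma

It remains to prove Lemma 4.3. Here we view layers as edges of $\Lambda$. The layers of $U$ at any one node are pairwise linked, so they form a tournament. We first use the girth of $\Lambda$ to show that almost every layer has many ancestors.

**Claim 6.1.** *There is a set $U^*\subseteq U$ with $|U\setminus U^*|\le3\rho\nu$ such that each layer of $U^*$ can be reached from at least $m^3$ distinct layers by directed paths of length $\rho$ inside $U$.*

*Proof.* Let $U_0:=U$. Let $U_{a+1}$ consist of the layers of $U_a$ that have at least two in-neighbors in $U_a$ at each of their two nodes. A tournament has at most three vertices of in-degree at most one, because any four vertices span six arcs. Hence $|U_a\setminus U_{a+1}|\le3\nu$. Put $U^*:=U_\rho$.

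Let $e_0\in U^*$, and let $z_0$ be one of its nodes. For $a=1,\dots,\rho$, choose an in-neighbor $e_a\in U_{\rho-a}$ of $e_{a-1}$ at the node $z_{a-1}$, and let $z_a$ be the other node of $e_a$. There are at least two choices at each step.

Each resulting sequence $e_1,\dots,e_\rho$ is a non-backtracking walk in $\Lambda$ starting at $z_0$. Since the girth exceeds $2\rho$, distinct walks end in distinct edges. This gives at least $2^\rho\ge m^3$ layers from which $e_0$ can be reached. ∎

*Proof of Lemma 4.3.* We choose the roots first and then the layers that dominate the rest.

**The roots.** Sample each layer of $U$ independently with probability $m^{-2}$. Let $Y$ contain the sampled layers, together with each layer of $U^*$ for which none of the ancestors in Claim 6.1 was sampled. A layer is added for the second reason with probability at most $e^{-m}\le m^{-2}$. So we can fix an outcome with $|Y|\le2|U|/m^2$.

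Grow a breadth-first forest from $Y$ along the directed links inside $U$. Every layer of $U^*$ belongs to this forest and has depth at most $\rho$.

**The dominating layers.** Assign each layer of $U^*$ to one of its two nodes, and consider the tournament of layers assigned to a node. In any tournament, a vertex of maximum out-degree and its out-neighbors make up at least half of the vertices. Pick such a layer, remove it together with its out-neighbors, and repeat on the rest, for at most four picks in total. At most a $1/16$ fraction of the tournament remains.

Let $X$ be the union of the forest paths from $Y$ to the at most $4\nu$ picked layers. Then $|X|\le4(\rho+1)\nu=\xi$, and $X$ carries a forest whose roots lie in $Y$. At most $3\rho\nu+|U|/16\le\xi+|U|/16$ layers of $U\setminus X$ lack an in-neighbor in $X$. ∎

This completes the proof of Theorem 1.

## 7 Matchings in One Round

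This section is independent of the preceding ones. The hard graph is in the style of [DK20]. The device of having each vertex send messages for two possible neighborhoods follows the reductions of [BMN+11].

**Theorem 2.** *For all large $n$ and $1\le\alpha\le\sqrt n$, every $(1,k)$-protocol that finds an $\alpha$-approximate maximum matching has $k=\Omega(n/\alpha^2)$. In particular, finding a maximal matching requires $k=\Omega(n)$.*

*Proof.* Let $a:=\lfloor n/(100\alpha)\rfloor$. We assume that $n-a$ is even, and otherwise leave one vertex isolated. Choose $a$ random *hubs*, and split the other vertices at random into *couples*. Each couple, and each pair containing a hub, is an edge independently with probability $1/2$. There are no other edges.

**The output reveals a random couple.** With probability $1-o(1)$, at least $n/5$ couples are edges. At most $a$ edges of a matching touch a hub. So with probability at least $0.65$, the output contains at least $b:=\lceil n/(10\alpha)\rceil$ couples, and all its pairs are edges.

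*Select* the first $b$ couples in the output if there are that many, and select none otherwise. Let $e$ be a uniformly random couple. Let $B$ indicate that $e$ is an edge, and let $S$ indicate that $e$ is selected. With $\theta:=2b/(n-a)\ge1/(5\alpha)$, we have

$$\Pr(S=1)\le\theta\qquad\text{and}\qquad\Pr(S=1,B=1)\ge0.65\,\theta.$$

Since $B$ is uniform, the mutual information satisfies

$$I(B;S)\ge0.65\,\theta\,\big(1-H_2(0.65)\big)=\Omega(1/\alpha),$$

where $H_2$ is the binary entropy function.

**The couple hides among the hubs.** The same distribution can be sampled in three independent steps.

1. Sample side information $\Sigma$. It consists of a random set $Q$ of $a+2$ vertices, random couples outside $Q$ with their edge bits, and a uniform bit for each pair with exactly one endpoint in $Q$.
2. Sample a uniformly random graph $F$ on the $a+2$ positions of $Q$.
3. Sample a uniformly random pair $e$ of these positions.

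Make $e$ a couple and the other vertices of $Q$ hubs. Use $F$ inside $Q$. Use the bits in $\Sigma$ elsewhere, except that the endpoints of $e$ get no edges leaving $Q$.

Given $F$ and $\Sigma$, each vertex of $Q$ has only two possible neighborhoods, according to whether it lies in $e$. Let $Z$ record the messages of every vertex of $Q$ for both. Then $Z$ has $2k(a+2)$ bits and does not depend on $e$. The neighborhoods of vertices outside $Q$ are determined by $\Sigma$ and $e$. So $(Z,\Sigma,e)$ determines $S$.

The bits of $F$ are independent of each other and of $(\Sigma,e)$. Therefore

$$I(B;S)\le I(F_e;Z\mid\Sigma,e)\le\frac{I(F;Z\mid\Sigma)}{\binom{a+2}{2}}\le\frac{4k}{a+1}.$$

Combining the two bounds gives $k=\Omega(n/\alpha^2)$. A maximal matching is a $2$-approximation, which gives the last statement. ∎

## A Upper Bounds via Sampling

The two protocols below are standard. We include them to show how close Theorems 1 and 2 are to optimal.

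**Proposition A.1.** *For $k\ge\log^3n$, an MIS can be found in $O(1+\log n/\log k)$ rounds.*

*Proof.* We simulate the greedy algorithm in a public random order. We use the following fact [ACG+15, GGK+18]: after the first $a$ vertices are processed, the undecided vertices induce a graph of maximum degree $O((n/a)\log n)$ with high probability.

Let $g\ge2$. By a Chernoff bound, each undecided vertex then has $O(g\log n)$ undecided neighbors among the first $ga$ vertices. In one round, all vertices announce whether they are undecided. In a second round, the undecided vertices list these neighbors, using $O(g\log^2n)$ bits each. Everyone can now extend the simulation from $a$ to $ga$ vertices.

Start with $a=1$ and take $g=\Theta(k/\log^2n)=\Omega(k^{1/3})$. ∎

**Proposition A.2** (cf. [DNO14]). *For $4\le\alpha\le\sqrt n$, an $\alpha$-approximate matching can be found in one round with $O((n/\alpha^2)\log^2n)$ bits per vertex.*

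*Proof.* Each non-isolated vertex sends $\ell=\lceil C(n/\alpha^2)\ln n\rceil$ independent uniformly random neighbors, for a large constant $C$. The referee returns a maximal matching of the sampled edges.

Let $\mu\ge1$ be the maximum matching size, and fix a set $T$ of $\tau:=\lfloor2\mu/\alpha\rfloor$ vertices. At least $2(\mu-\tau)\ge\mu$ vertices outside $T$ have a neighbor outside $T$. Each sample of such a vertex avoids $T$ with probability at least $1/(\tau+1)$. So $T$ covers all sampled edges with probability at most

$$\exp\big(-\ell\mu/(\tau+1)\big)\le n^{-\tau-1}.$$

By a union bound, with probability at least $1-1/n$, the sampled edges have no vertex cover of size $\tau$. The returned matching then has more than $\mu/\alpha$ edges. ∎
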